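\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\def \CC {\mathbb{C}}
\def \RR {\mathbb{R}}
\def \PP {\mathbb{P}}
\def \GG {\mathcal{G}}
\def \DD {\mathcal{D}}
\def \ddb {\sqrt{-1}\partial\bar\partial}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\title{Ricci flow singularity models with unbounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}

\maketitle

\begin{abstract}
We show that a singularity model of the Ricci flow on a closed manifold need not have bounded curvature. This disproves, in every dimension at least $36$, a folklore conjecture recorded by Chow--Freedman--Shin--Zhang \cite{CFSZ20}. The example is a K\"ahler--Ricci flow on a projective manifold whose Type I rescalings at a fixed point subconverge smoothly, along every sequence of scales, to a complete shrinker. The scalar curvature of the limit is bounded, while its Riemann curvature grows at least like a power of the distance. The main tool is the monotonicity of a Ding functional, applied first along the closed flow and then along the end of the limit.
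\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The blow-up analysis of Hamilton \cite{Ham95} and Perelman \cite{Per02} replaces a finite-time singularity of the Ricci flow with an ancient solution. Much of the theory of ancient solutions is then developed under the hypothesis
\begin{equation}\label{bdd}
\sup_{M\times I}|{\Rm}|<\infty\quad\text{ for every compact time interval }I.
\end{equation}
A flow on a closed manifold satisfies (\ref{bdd}). A pointed smooth limit of such flows, however, comes only with curvature bounds on compact sets.

This issue is visible in the work of Chan--Ma--Zhang \cite{CMZ21}. They consider an ancient solution satisfying (\ref{bdd}) whose Type I rescalings converge smoothly (their Assumption B). They prove that the limit is both Perelman's asymptotic shrinker and Bamler's tangent flow at infinity \cite{Bam20}. No curvature bound is available on the limit, and several of their arguments are designed to do without one. It is natural to ask whether the bound can really be lost in such a limit. For finite-time singularities, the expected answer has been that it cannot.

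Recall that a \emph{singularity model} is a complete nonflat ancient solution which is a pointed Cheeger--Gromov--Hamilton limit of parabolic blow-ups of a Ricci flow on a closed manifold at a finite singular time. Chow--Freedman--Shin--Zhang \cite{CFSZ20} record the following as folklore.
\\

\noindent\textbf{Conjecture:} Every singularity model has bounded curvature.
\\

The conjecture holds in dimension three \cite{Per02}. It clearly holds for Type I blow-ups of Type I flows, and all finite-time singularities on compact K\"ahler surfaces are now known to be of Type I \cite{CHM25,CCHZ26,XZ26}. In dimension four, steady soliton singularity models have bounded curvature and shrinking ones have at most quadratic curvature growth \cite{CFSZ20}. Four-dimensional shrinkers with bounded scalar curvature have bounded curvature \cite{MW15}. In all dimensions, the curvature of a shrinker with bounded Ricci curvature grows at most polynomially \cite{MW11}. See \cite{LOQW26} for a result in dimension five under an entropy condition. In the K\"ahler case the scalar curvature is under control, both along closed flows \cite{JS26} and on shrinkers \cite{LZ26}.

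Our main theorem shows that the conjecture is false, already for smooth Type I blow-ups at a fixed point of a K\"ahler--Ricci flow.

\begin{Theorem}\label{main}
There are a projective manifold $M$ of complex dimension $18$, a compact group $\GG$ of automorphisms of $M$, a K\"ahler class on $M$, and a point $o\in M$ with the following property. Let $\omega(t)$ be the K\"ahler--Ricci flow starting at $t=-1$ from any $\GG$-invariant metric in this class. Then the flow becomes singular at $t=0$, and every sequence $\tau_i\searrow0$ has a subsequence for which the following hold.
\begin{enumerate}[(1)]
\item In the smooth Cheeger--Gromov--Hamilton sense,
\[
\big(M,\tau_i^{-1}\omega(\tau_it),o\big)\longrightarrow\big(X,\omega_\infty(t),o\big)_{t\in(-\infty,0)},
\]
where $X$ is the complement of a smooth divisor in $M$.
\item The limit is the self-similar flow of a complete K\"ahler--Ricci shrinker.
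\item $\sup_X|{\Rm}_{\omega_\infty(t)}|=\infty$ for every $t<0$.
\end{enumerate}
\end{Theorem}

The limit is in particular a shrinker with unbounded curvature. A counterexample to the conjecture requires more than such a soliton, because a noncompact shrinker is not known in general to arise from a closed flow. This is known for asymptotically conical shrinkers by Stolarski \cite{Sto22}, and for particular K\"ahler examples \cite{GS16,BCCD24}; all of these have bounded curvature. We do not start from a soliton. We prove directly that the closed flow converges, and the soliton is produced by the flow.

The loss of the curvature bound is quantitative. Let $\eta>0$ be the unique solution of
\begin{equation}\label{eta}
\int_0^4(x-3)\,x^3(5-x)\,e^{\eta x}\,dx=0;
\end{equation}
numerically, $\eta\approx0.07$.

\begin{Theorem}\label{rate}
Every limit $(X,\omega_\infty(-1))$ in Theorem \ref{main} has bounded scalar curvature. For each $\gamma<\frac32\eta$, it satisfies
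\[
\sup_{B(o,\rho)}|{\Rm}|\geq\rho^{\gamma}\quad\text{ for all large }\rho.
\]
\end{Theorem}

\begin{Corollary}\label{alldim}
In every real dimension at least $36$, there is a singularity model with bounded scalar curvature and unbounded Riemann curvature.
\end{Corollary}

Thus the theorem of \cite{MW15} does not extend to high dimensions, even for singularity models. The next corollary concerns the finite-time form of the locally uniformly Type I condition used in \cite{CMZ21}. That condition allows the curvature bound to depend on the rescaled radius, and this dependence cannot be removed.

\begin{Corollary}\label{local}
For the flow in Theorem \ref{main}, let $k(\rho,t)$ be the supremum of $|t|\,|{\Rm}|$ over $B_t(o,\rho\sqrt{|t|})\times[2t,t]$. Then
\[
\limsup_{t\nearrow0}k(\rho,t)<\infty\quad\text{ for every }\rho,\qquad\text{ but }\qquad\lim_{\rho\to\infty}\liminf_{t\nearrow0}k(\rho,t)=\infty.
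\]
\end{Corollary}

The proof of Theorem \ref{main} rests on a competition between two barycenters. The manifold $M$ is a twisted bundle whose fiber $F$ is a K-unstable Fano manifold. Invariant metrics correspond to convex functions of three variables, and stability is governed by the barycenter of a measure on a polyhedron. Near the center of the singularity, the twisting moves the barycenter to the stable side. A Ding functional is then coercive and almost monotone, and this gives smooth convergence of the rescaled flows. Far out on the limit, the twisting fades. The fibers then evolve, as functions of the logarithm of the soliton potential, almost by the K\"ahler--Ricci flow of $F$. The same functional now shows that they degenerate at a definite rate, and an exact formula converts this into growth of the curvature.

Several ingredients are borrowed. The reduction to a real Monge--Amp\`ere equation and the role of the barycenter come from Wang--Zhu \cite{WZ04} and, for spherical varieties, from Delcroix \cite{Del20}. Delcroix also studied blow-ups of quadrics such as our $F$ \cite{Del19}. The Ding functional on convex functions, and the use of Morrey's inequality on the polytope, follow Berman--Berndtsson \cite{BB13}. Li--Tian--Zhu \cite{LTZ24} discovered that the flow on an unstable spherical Fano manifold can be of Type II; in their examples the Type I limit is a singular variety. The view of K\"ahler--Ricci shrinkers as Fano fibrations is due to Sun--Zhang \cite{SZ24}.
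\\

\textbf{Remarks:}
\begin{enumerate}
\item Theorem \ref{rate} and the scalar curvature bound in Corollary \ref{alldim} use the recent theorem of Li--Zhang \cite{LZ26}. Theorem \ref{main} does not.
\item We have not tried to minimize the dimension, and our argument says nothing about the conjecture in dimension four. It also leaves open whether the asymptotic shrinker of an \emph{ancient} solution satisfying (\ref{bdd}) can have unbounded curvature.
\end{enumerate}

The sections are arranged as follows. In section 2 we define $M$ and set up the convex functions and the Ding functional. In section 3 we compute the two barycenters. In section 4 we prove the monotonicity along the closed flow. In section 5 we prove Theorem \ref{main}(1)(2). In section 6 we prove Theorem \ref{main}(3), Theorem \ref{rate}, and the corollaries.

\section{Preliminaries}

\subsection{The K\"ahler--Ricci flow}

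We write the flow as $\partial_t\omega=-\Ric(\omega)$, which is the Ricci flow up to a constant rescaling of time. We set $\Delta=\tr_\omega\ddb$, $R=\tr_\omega\Ric$, and $\Box=\partial_t-\Delta$. A \emph{K\"ahler--Ricci shrinker} is a complete K\"ahler metric with
\[
\Ric(\omega)+\ddb f=\omega,\qquad\nabla^{1,0}f\ \text{ holomorphic}.
\]
We use the following known results.

\begin{Proposition}\label{known}
\begin{enumerate}[(1)]
\item \emph{(\cite{TZ06})} On a closed manifold, the flow exists as long as its evolving cohomology class is K\"ahler.
\item \emph{(Parabolic Schwarz lemma, \cite{ST07})} If $\omega^0$ is a fixed K\"ahler metric on a closed manifold, then every flow satisfies $\Box\log\tr_\omega\omega^0\leq C_0\tr_\omega\omega^0$, where $C_0$ depends only on $\omega^0$.
\item \emph{(\cite{SW12})} Suppose a flow satisfies $C^{-1}\omega^0\leq\omega(t)\leq C\omega^0$ on $O\times[t_0,t_1]$, where $O$ is open. Then all derivatives of $\omega(t)$ are bounded on compact subsets of $O\times(t_0,t_1]$, in terms of $C$, $\omega^0$, and the subset.
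\item \emph{(\cite{CZ10})} The potential of a complete noncompact shrinker is comparable, outside a compact set, to the square of the distance from a fixed point.
\item \emph{(\cite{LZ26})} Every K\"ahler--Ricci shrinker has bounded scalar curvature.
\end{enumerate}
\end{Proposition}

\subsection{The manifold}

Consider five groups of coordinates
\[
(v,v_0)\in\CC^5\times\CC,\qquad(w_+,w_-)\in\CC^2,\qquad A\in\CC^7,\qquad B\in\CC^7,\qquad(\zeta,\zeta_0)\in\CC^2,
\]
none of which is allowed to be the zero vector. Let $q$ denote the sum of the squares of the entries of a vector, and impose the equation
\begin{equation}\label{quadric}
q(v)=v_0^2\,w_+w_-.
\end{equation}
This hypersurface is smooth, since the differential of the equation vanishes only where $v=0$ and $v_0^2w_\pm=0$. The torus $(\CC^*)^5$ acts freely on it with the weights
\[
\begin{array}{cccccccc}
v&v_0&w_+&w_-&A&B&\zeta&\zeta_0\\\hline
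1&1&0&0&0&0&0&0\\
1&0&1&1&0&0&0&0\\
0&0&-1&1&1&0&-1&0\\
0&0&1&-1&0&1&-1&0\\
0&0&0&0&0&0&1&1
\end{array}
\]
Let $M$ be the quotient. It is a smooth hypersurface of dimension $n=18$ in a tower of projective bundles. It fibers over $\PP(\mathcal O(-1,-1)\oplus\mathcal O)\to\PP^6\times\PP^6$, and the fiber $F$ is the blow-up of the quadric $Q^5$ along a subquadric $Q^3$. We set
\[
X:=\{\zeta_0\neq0\},\qquad o:=\{v=0,\ w_-=0,\ \zeta=0,\ A=B=(1,0,\dots,0)\}\in X.
\]
The group $\GG:=SO(5)\times U(7)\times U(7)\times U(1)^2$ acts on $M$. The first three factors act on $v,A,B$. One circle rotates $w_+$ and $w_-$ in opposite directions, and the other rotates $\zeta$.

By adjunction, $-K_M$ is the line bundle of weight $(4,5,6,6,2)$. Define
\begin{gather*}
N_1:=|w_+|^2|A|^4+|w_-|^2|B|^4,\qquad N_2:=|v|^2|A|^2|B|^2+|v_0|^2N_1,\\
N_3:=|\zeta|^2|A|^2|B|^2+|\zeta_0|^2,\qquad N:=N_2^4N_1N_3^2|A|^2|B|^2 .
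\end{gather*}
Then $N$ has weight $(4,5,6,6,2)$. So it defines a smooth volume form $\Theta$ on $M$ whose Ricci form is $\omega^0:=\ddb\log N$. The logarithm of each factor of $N$ is plurisubharmonic, and each stage of the tower has a factor which is strictly positive on its fibers. Hence $\omega^0$ is K\"ahler. The form $\chi:=\ddb\log N_3$ is semipositive and satisfies $\chi^n=0$. The class in Theorem \ref{main} is $[\omega^0+\chi]$.

\subsection{Invariant metrics and convex functions}

On the dense open set where $v_0w_+w_-\zeta\zeta_0A_1B_1\neq0$, we normalize
\[
v_0=\zeta_0=A_1=B_1=w_+w_-=1,
\]
which determines the coordinates up to the sign of $(v,w_\pm)$. Then $q(v)=1$. Write $A=(1,A')$, $B=(1,B')$, $\alpha=\log|A|^2$, and $\beta=\log|B|^2$. The $\GG$-orbits are parametrized by $r=(r_1,r_2,r_3)\in[0,\infty)\times\RR^2$, where
\[
\cosh r_1=|v|^2,\qquad r_2=\log|w_+|^2+\alpha-\beta,\qquad r_3=\log|\zeta|^2+\alpha+\beta.
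\]
We regard a smooth invariant function as a smooth function on $\RR^3$ that is even in $r_1$. The closures $X_\Lambda$ of the sets $\{r_3\leq\Lambda\}$ are compact and exhaust $X$. Translations in $r_2$ and $r_3$ are induced by the complexification of $U(1)^2$. These automorphisms of $M$ preserve $X$ and fix $o$.

Let $\Omega_Q$ be the $SO(5,\CC)$-invariant volume form on $\{q(v)=1\}$, and let
\[
\Omega:=\Omega_Q\wedge\frac{dw_+}{w_+}\wedge\frac{d\zeta}{\zeta}\wedge dA'\wedge dB'.
\]
In our normalization the residue form of (\ref{quadric}) is a constant multiple of $\zeta\Omega$. Therefore
\begin{gather*}
\Theta=e^{-u^0-7\alpha-7\beta}|\Omega|^2,\qquad\omega^0=\ddb(u^0+7\alpha+7\beta),\qquad\chi=\ddb\log(1+e^{r_3}),\\
u^0:=4\log(\cosh r_1+2\cosh r_2)+\log(2\cosh r_2)+2\log(1+e^{r_3})-r_3 .
\end{gather*}

We use the following holomorphic coordinates $(\varrho_1,\varrho_2,\varrho_3,\mathbf e,A',B')$, with $\mathbf e\in\CC^3$ small:
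\begin{equation}\label{coords}
v=\Big(\sqrt{1-q(\mathbf e)}\cosh\varrho_1,\ \sqrt{-1}\sqrt{1-q(\mathbf e)}\sinh\varrho_1,\ \mathbf e\Big),\qquad w_+=e^{\varrho_2},\qquad\zeta=e^{\varrho_3}.
\end{equation}
In these coordinates
\begin{equation}\label{normv}
\cosh r_1=|1-q(\mathbf e)|\cosh(2\operatorname{Re}\varrho_1)+|\mathbf e|^2.
\end{equation}
Every orbit in this open set meets the slice $\mathbf e=0$, $A'=B'=0$, on which $r_j=2\operatorname{Re}\varrho_j$. Let
\[
\omega=\ddb\big(u(r)+7\tau(\alpha+\beta)\big),
\]
and write $u_j$ for the partial derivatives of $u$. On the slice, $\omega$ is block diagonal, with blocks
\[
D^2u,\qquad\frac{u_1}{\sinh r_1}I_3,\qquad(7\tau+u_3+u_2)I_6,\qquad(7\tau+u_3-u_2)I_6 .
\]
Thus $D^2u>0$ whenever $\omega$ is K\"ahler. Put $J:=\sinh^3r_1$. After fixing the constant in $|\Omega|^2$, we have
\begin{equation}\label{MA}
\omega^n=\MA_\tau(u)\,e^{-7\alpha-7\beta}|\Omega|^2,\qquad\MA_\tau(u):=\frac{u_1^3\big((7\tau+u_3)^2-u_2^2\big)^6}{J}\det D^2u .
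\end{equation}

We denote the dual variables by $p=(x,z,y)=\nabla u$, and we set
\[
\Sigma:=\{(x,z):|x|\leq4,\ |x|+|z|\leq5\},\qquad P:=\Sigma\times[-1,\infty),\qquad P_k:=\Sigma\times[-1,k].
\]
A superscript $+$ denotes the part where $x\geq0$. For a compact set $Q$, let $h_Q(r):=\max_{p\in Q}p\cdot r$. Since $h_\Sigma=4\max(|r_1|,|r_2|)+|r_2|$, we have
\begin{equation}\label{u0}
u^0=h_{P_1}+O(1).
\end{equation}

\subsection{The Ding functional}

Let $d\in\{2,3\}$, and let $p_*:=(3,0)$ or $(3,0,0)$ accordingly. Note that $p_*$ is interior to $\Sigma$ or $P$, and that $J\leq e^{p_*\cdot r}$ for $r_1\geq0$. Let $U$ be a smooth function on $\RR^d$, even in $r_1$, with $D^2U>0$ and $p_*\in\nabla U(\RR^d)$. Let $\Phi=U^*$ be its Legendre transform. We define
\[
Z(U):=\int_{r_1>0}e^{-U}J\,dr,\qquad\theta(U):=(\nabla U)_*\big(Z(U)^{-1}e^{-U}J\,dr|_{r_1>0}\big),
\]
and, for a probability measure $\nu$,
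\[
\DD(U,\nu):=\int\Phi\,d\nu-\log Z(U).
\]
The functional $\DD$ is unchanged when a constant is added to $U$. We also write
\[
\tilde\Phi(p):=\Phi(p)-\Phi(p_*)-\nabla\Phi(p_*)\cdot(p-p_*)\geq0 .
\]
Since $\Phi$ is even in $x$, we have $\Phi_x(p_*)>0$.

\begin{Lemma}\label{coercive}
Let $\nu$ have barycenter $\bar p$, and suppose that its density is at least $c_0>0$ on $B(p_*,\frac12)$. Then
\[
\DD(U,\nu)\geq\nabla\Phi(p_*)\cdot(\bar p-p_*)+\frac12\int\tilde\Phi\,d\nu-C(c_0).
\]
\end{Lemma}

\begin{proof}
By the sub-mean value inequality, $\tilde\Phi\leq C\int\tilde\Phi\,d\nu$ on $B(p_*,\frac14)$. Since $\tilde\Phi$ is convex and vanishes at $p_*$, there is $\varepsilon=\varepsilon(c_0)$ such that $\tilde\Phi\leq\frac12\int\tilde\Phi\,d\nu$ on $B(p_*,\varepsilon)$. With $r_*=\nabla\Phi(p_*)$, we have
\begin{equation}\label{shift}
U(r)-p_*\cdot r+\Phi(p_*)=\sup_p\big[(p-p_*)\cdot(r-r_*)-\tilde\Phi(p)\big].
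\end{equation}
The right side is at least $\varepsilon|r-r_*|-\frac12\int\tilde\Phi\,d\nu$. Hence $\log Z(U)\leq\Phi(p_*)+\frac12\int\tilde\Phi\,d\nu+C$, and the lemma follows.
\end{proof}

We use the same letter for a measure and for its density. The relative entropy of two probability measures is $H(\nu|\theta):=\int\log(\nu/\theta)\,d\nu\geq0$. Pinsker's inequality gives
\begin{equation}\label{pinsker}
\int\Big|\log\frac\nu\theta\Big|\,d\nu\leq H(\nu|\theta)+2\int(\theta-\nu)_+\leq H(\nu|\theta)+\sqrt{2H(\nu|\theta)}.
\end{equation}

\section{The two barycenters}

In this section we show that the barycenters associated with $F$ and with $X$ lie on opposite sides of $\{x=3\}$.

Let $\nu$ be the probability measure on $\Sigma^+$ with density proportional to $x^3$. We have
\[
\int_0^4x^3(5-x)\,dx=\frac{576}5,\qquad\int_0^4(x-3)x^3(5-x)\,dx=-\frac{64}{15}.
\]
Therefore
\begin{equation}\label{barF}
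\nu\ \text{ has barycenter }\ \big(3-\tfrac1{27},\,0\big).
\end{equation}
It follows that (\ref{eta}) has a unique solution $\eta$, and that $\eta>0$. The probability measure $\nu_*$ proportional to $e^{\eta x}\nu$ has barycenter $p_*$.
\\

\textbf{Remark:} Formula (\ref{barF}) says that $F$ is K-unstable, and it can be checked algebraically. Let $L$ be the hyperplane class of $Q^5$ and $E$ the exceptional divisor, so that $-K_F=5L-E$. For $1\leq b\leq5$, the class $5L-bE$ is nef and has volume $2(5-b)^4(5+4b)$. The expected vanishing order along $E$ is therefore $\frac{28}{27}>1$. We include this check because the arXiv version of \cite{Del19} lists the codimension-two blow-ups among the K\"ahler--Einstein cases. No result of that paper is used here.
\\

For $\xi>0$, consider the probability measure
\[
\mu:=c_\xi\,x^3\big((7+y)^2-z^2\big)^6e^{-\xi y}\,dp\quad\text{ on }\quad P^+ .
\]
The mean of $y$ tends to $+\infty$ as $\xi\to0$, and to $-1$ as $\xi\to\infty$. From now on we fix $\xi$ so that this mean is zero.

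\begin{Proposition}\label{barX}
The barycenter of $\mu$ is $(\bar x,0,0)$ with $\bar x>3$.
\end{Proposition}

\begin{proof}
The mean of $z$ vanishes by symmetry. Put $\rho=7+y\geq6$, and let $m(\rho)$ be the conditional mean of $x-3$ given $y$. It suffices to show
\begin{equation}\label{linear}
m(\rho)\geq\frac{7-\rho}{54}\quad\text{ for all }\rho\geq6,\quad\text{ with strict inequality for }\rho\leq9,
\end{equation}
because the right side has mean zero.

Given $y$, the density is proportional to $x^3(1-z^2/\rho^2)^6$. By symmetry we may restrict to $z\geq0$. Given also $z$, the mean of $x$ is $\frac45b(z)$, where $b(z)=\min(4,5-z)$ is nonincreasing. For $\rho'>\rho$, the ratio $(\rho'^2-z^2)/(\rho^2-z^2)$ is increasing in $z$. By Chebyshev's correlation inequality, $m$ is nonincreasing. Its limit at infinity is $-\frac1{27}$, by (\ref{barF}). So (\ref{linear}) holds for $\rho\geq9$, and it remains to prove
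\begin{equation}\label{twovalues}
m(7)>\tfrac1{54}\quad\text{ and }\quad m(9)>0.
\end{equation}

Let $\Gamma(z):=\int_0^{b(z)}x^3(x-3)\,dx=b^4(4b-15)/20$. Then $m(\rho)$ is the quotient of
\[
I(\rho):=\int_0^5\Gamma(z)\Big(1-\frac{z^2}{\rho^2}\Big)^6dz
\]
by a positive number not exceeding $\frac{576}5$. The moments
\[
\int_0^5z^{2k}\Gamma\,dz=\frac1{2k+1}\int_0^4x^3(x-3)(5-x)^{2k+1}dx
\]
are $-\frac{64}{15}$, $-\frac{704}7$, and $-\frac{1225024}{1575}$ for $k=0,1,2$. Moreover, $\Gamma\leq\frac{64}5$, and $\Gamma>0$ only for $z<\frac54$. Hence $\int z^6\,\Gamma_+\,dz<9$. For $s\in[0,1]$, Taylor's theorem gives $(1-s)^6=1-6s+15s^2-20\vartheta s^3$ with $\vartheta\in[0,1]$. Consequently
\[
I(\rho)\geq-4.27+\frac{603}{\rho^2}-\frac{11667}{\rho^4}-\frac{180}{\rho^6}.
\]
This gives $I(7)>3$ and $I(9)>1$, which imply (\ref{twovalues}).
\end{proof}

\section{The Ding functional along the closed flow}

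Let $\omega(t)$ be the flow in Theorem \ref{main}. Its class is $|t|[\omega^0]+[\chi]$. By Proposition \ref{known}(1), it exists on $[-1,0)$. Its volume tends to zero as $t\nearrow0$, so it is singular at $t=0$. We write
\[
\omega(t)=|t|\omega^0+\chi+\ddb\psi,\qquad\dot\psi=\log\frac{\omega^n}{\Theta},
\]
with $\psi$ invariant, and we put $u:=|t|u^0+\log(1+e^{r_3})+\psi$. By (\ref{MA}),
\begin{equation}\label{flow}
\omega(t)=\ddb\big(u+7|t|(\alpha+\beta)\big),\qquad\dot u=\log\MA_{|t|}(u).
\end{equation}
By (\ref{u0}), $\nabla u(\cdot,t)$ is a diffeomorphism from $\RR^3$ onto the interior of $|t|\Sigma\times[-|t|,1+|t|]$.

\begin{Lemma}\label{basic}
There is a constant $C$ such that, for all $t\in[-1,0)$,
\[
|\psi|\leq C,\qquad\ddot u\leq C,\qquad u_{33}\leq C(u_3+2|t|).
\]
\end{Lemma}

\begin{proof}
At a spatial maximum of $\psi$ we have $\dot\psi\leq C$. At a spatial minimum we have $\dot\psi\geq n\log|t|-C$, which is integrable in $t$. This proves the first estimate. The second holds because $\ddot u=-R$ and the minimum of $R$ is nondecreasing.

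The third is a Perelman-type gradient estimate (cf. \cite{JST23}). The function $y=u_3$ extends smoothly to $M$, and $\nabla^{1,0}y$ is the holomorphic vector field $Y=\zeta\partial_\zeta$. Let $E:=|Y|^2=u_{33}$ and $\hat y:=y+2|t|\geq|t|$. Differentiating (\ref{flow}) in $r_3$ gives $\Box y=0$, so $\Box\hat y=-2$. The Bochner formula gives $\Box E=-|\nabla Y|^2$.

Consider a positive maximum of $E/\hat y$ on $M\times[-1,t_1]$ which is attained after the initial time. There $\partial E=(E/\hat y)\,\partial y$, so that $E^3/\hat y^2=|\partial E|^2\leq E|\nabla Y|^2$. Hence
\[
0\leq\Box\frac E{\hat y}=-\frac{|\nabla Y|^2}{\hat y}+\frac{2E}{\hat y^2}\leq\frac E{\hat y^2}\Big(2-\frac E{\hat y}\Big).
\]
Thus $E/\hat y\leq2$ at that point, and the estimate follows.
\end{proof}

We now normalize the flow. For $\sigma\geq0$, let
\begin{equation}\label{normalize}
U(r,\sigma):=e^\sigma u\big(r_1,r_2,r_3-\xi\sigma,-e^{-\sigma}\big)+\kappa(\sigma).
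\end{equation}
The image of $\nabla U$ is the interior of $P_{1+e^\sigma}$. By the homogeneity of (\ref{MA}),
\[
\partial_\sigma U=\log\MA_1(U)+U-\xi U_3+\kappa'-\kappa-n\sigma .
\]
Write $Z=Z(U)$ and $\theta=\theta(U)$. At $p=\nabla U(r)$, the density of $\theta$ is $e^{-U}J/(Z\det D^2U)$. Therefore
\[
\frac\mu\theta=c_\xi Z\,\MA_1(U)\,e^{U-\xi U_3}.
\]
The quantity $\kappa+\log Z$ does not depend on the choice of $\kappa$. So we can choose $\kappa$, by a single integration, such that
\begin{equation}\label{kappa}
\kappa'-\kappa-n\sigma=\log(c_\xi Z).
\end{equation}
With $\Phi=U^*$, the flow then becomes
\begin{equation}\label{nflow}
\partial_\sigma U=\log\frac\mu\theta,\qquad\partial_\sigma\Phi=\log\frac\theta\mu .
\end{equation}
Let $\mu_\sigma$ be the probability measure obtained by conditioning $\mu$ on $\{y\leq e^\sigma\}$.

\begin{Proposition}\label{mono}
There is a constant $C$ such that, for all large $\sigma$,
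\[
\Phi_x(p_*,\sigma)+\int\tilde\Phi\,d\mu_\sigma\leq C.
\]
Moreover, for every $T>0$,
\[
\lim_{\sigma_0\to\infty}\int_{\sigma_0-T}^{\sigma_0+T}\int|\partial_\sigma\Phi|\,d\mu_\sigma\,d\sigma=0.
\]
\end{Proposition}

\begin{proof}
The bound on $\psi$ shows that $u^*$ is uniformly bounded on its domain. Since $\Phi(p)=e^\sigma u^*(e^{-\sigma}p)+\xi\sigma y-\kappa$, we obtain the crude estimates
\begin{equation}\label{crude}
\osc\Phi\leq Ce^{2\sigma},\qquad|\nabla\Phi(p_*)|\leq Ce^{2\sigma}.
\end{equation}
On the other hand, the following three quantities are $O(\exp(-\xi e^\sigma/2))$: the number $\log\mu(y\leq e^\sigma)$, the distance between the barycenters of $\mu_\sigma$ and $\mu$, and the total variation of $\partial_\sigma\mu_\sigma$. The last of these measures has total mass zero.

Let $L(\sigma):=\DD(U(\cdot,\sigma),\mu_\sigma)$. Locally uniformly in $\sigma$, we have $U=h_{P_{1+e^\sigma}}+O(1)$ and $\partial_\sigma U=e^\sigma\max(r_3,0)+O(1)$. Also, $r_3$ is bounded above on $\{y\leq e^\sigma\}$, because $y=1+e^\sigma$ on $M\setminus X$. So we may differentiate under the integral signs. By (\ref{nflow}) and (\ref{crude}),
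\begin{align*}
L'&=\int\log\frac\theta\mu\,d\mu_\sigma-\int\log\frac\theta\mu\,d\theta+\int\Phi\,d(\partial_\sigma\mu_\sigma)\\
&\leq-H(\mu_\sigma|\theta)-H(\theta|\mu)+Ce^{-\sigma}.
\end{align*}
Hence $L$ is bounded above. By Lemma \ref{coercive}, Proposition \ref{barX}, and (\ref{crude}),
\[
L\geq(\bar x-3)\,\Phi_x(p_*)+\frac12\int\tilde\Phi\,d\mu_\sigma-C.
\]
Both of the first two terms on the right are nonnegative, so the first assertion follows. It also follows that $L$ is bounded below, and hence that $\int^\infty H(\mu_\sigma|\theta)\,d\sigma<\infty$. The second assertion is now a consequence of (\ref{nflow}), (\ref{pinsker}), and the Cauchy--Schwarz inequality.
\end{proof}

\section{Smooth convergence of the rescaled flows}

In this section we prove Theorem \ref{main}(1)(2). Fix $\tau_i\searrow0$, and set
\begin{gather*}
\sigma_i:=-\log\tau_i,\qquad b_i:=\big(0,\Phi_z(p_*,\sigma_i),\Phi_y(p_*,\sigma_i)\big),\\
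U_i(r,\sigma):=U(r+b_i,\sigma_i+\sigma)+\Phi(p_*,\sigma_i).
\end{gather*}
Each $U_i$ solves (\ref{nflow}). Its Legendre transform $\Phi_i$ satisfies
\[
\Phi_i(\cdot,0)=\tilde\Phi(\cdot,\sigma_i)+\Phi_x(p_*,\sigma_i)(x-3).
\]
Throughout this section $i$ is large, and all estimates are uniform in $i$ and locally uniform in time.

By Proposition \ref{mono}, the functions $\Phi_i(\cdot,0)$ are bounded in $L^1(P_k^+,\mu)$ for every $k$, and
\begin{equation}\label{stationary}
\Phi_i(\cdot,\sigma)-\Phi_i(\cdot,0)\to0\quad\text{ in }\quad L^1(P_k^+,\mu).
\end{equation}
The functions $\Phi_i$ are convex and even in $x$. So they are bounded, together with their gradients, on compact subsets of the interior of $P$. This has two consequences:
\begin{enumerate}[(a)]
\item $U_i\geq h_Q-C_Q$ for every compact subset $Q$ of the interior of $P$;
\item the point at which $\nabla U_i=p_*$ is bounded, and so is the value of $U_i$ there.
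\end{enumerate}
By (a), $e^{-U_i}J\leq Ce^{-c|r|}$. By (b) and the fact that $\nabla U_i\in P$, we have $U_i\leq C(1+|r|)$ on a fixed half-space $\{r_3\leq-C\}$. Hence $|\log Z(U_i)|\leq C$.

Let $\kappa_i$ solve (\ref{kappa}) with $Z=Z(U_i)$ and $\kappa_i(0)=0$. Then $\kappa_i$ and $\kappa_i'$ are bounded. We undo the normalization (\ref{normalize}) by setting
\[
u_i(r,t):=|t|\Big(U_i(r_1,r_2,r_3+\xi\sigma,\sigma)-\kappa_i(\sigma)\Big),\qquad t=-e^{-\sigma}.
\]
Then $u_i$ solves (\ref{flow}). Up to a function of $t$, it is a translate in $(r_2,r_3)$ of $\tau_i^{-1}u(\cdot,\tau_it)$. It is therefore a potential of
\[
\omega_i(t):=\tau_i^{-1}\Psi_i^*\,\omega(\tau_it),
\]
where $\Psi_i$ is an automorphism of $M$ which preserves $X$ and fixes $o$. The last two estimates of Lemma \ref{basic} hold for $u_i$ with the same constant. Properties (a) and (b) hold for $u_i$, with $|t|Q$ and $|t|p_*$ in place of $Q$ and $p_*$.

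The next lemma extends these interior bounds to the boundary of $P$.

\begin{Lemma}\label{C0}
For all $\Lambda$ and all $k\geq1$, we have
\begin{align}
u_i&\leq|t|\,h_{P_1}+C_\Lambda\quad\text{ on }\{r_3\leq\Lambda\},\label{upper}\\
u_i&\geq|t|\,h_{P_k}-C_k\quad\text{ on }\RR^3.\label{lower}
\end{align}
\end{Lemma}

\begin{proof}
Consider the line in the $r_3$-direction through the point in (b). On this line, $-|t|\leq\partial_3u_i$, and the third estimate of Lemma \ref{basic} shows that $\partial_3u_i\leq C_\Lambda$ for $r_3\leq\Lambda$. So (\ref{upper}) holds on the line. It then holds on all of $\{r_3\leq\Lambda\}$, because $(\partial_1u_i,\partial_2u_i)\in|t|\Sigma$.

To prove (\ref{lower}), we use the bound $\ddot u_i\leq C$, which implies
\begin{equation}\label{concave}
|t|\,\dot u_i(r,t)\leq u_i(r,t)-u_i(r,2t)+C.
\end{equation}
Let $S:=\{r:r_1>0,\ \nabla u_i(r,t)\in|t|P_k\}$. By convexity and (b), $u_i(\cdot,t)\leq|t|h_{P_k}+C_k$ on $S$. The set $\frac34P_k+\frac14p_*$ lies in the interior of $P$. Applying (a) to it at time $2t$ gives
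\[
u_i(r,2t)\geq\tfrac32|t|\,h_{P_k}(r)+\tfrac12|t|\,p_*\cdot r-C_k.
\]
By (\ref{flow}) and (\ref{concave}), on $S$ we obtain
\[
\MA_{|t|}(u_i)\,J\leq C_k\exp\Big(-\tfrac12\big(h_{P_k}(r)-p_*\cdot r\big)\Big)\leq C_ke^{-c|r|}.
\]
On $|t|P$ we have $(7|t|+y)^2-z^2\geq11t^2$. The change of variables $p=\nabla u_i(r)$ therefore gives
\[
\int_{|t|P_k^+}|\nabla u_i^*|^{20}\,x^3\,dp\leq C\int_S|r|^{20}\MA_{|t|}(u_i)\,J\,dr\leq C_k.
\]
Since $x^{-3/4}$ is integrable on $|t|P_k^+$, H\"older's inequality bounds $\nabla u_i^*$ in $L^4(|t|P_k^+)$. By Morrey's inequality on this three-dimensional convex polytope, the oscillation of $u_i^*$ is bounded. Its value at $|t|p_*$ is bounded by (b). Since $u_i^*$ is even in $x$, we conclude that $u_i^*\leq C_k$ on $|t|P_k$. This is (\ref{lower}).
\end{proof}

\begin{Lemma}\label{C2}
For every $\Lambda$, we have $C_\Lambda^{-1}\omega^0\leq\omega_i(t)\leq C_\Lambda\omega^0$ on $X_\Lambda$.
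\end{Lemma}

\begin{proof}
Let $\psi_i:=u_i-|t|u^0$. The function $\psi_i-\tau_i^{-1}\log(1+e^{r_3})$ extends smoothly to $M$. So $\psi_i$ is smooth on $X$ and tends to $+\infty$ along $M\setminus X$. On $X$ it satisfies
\[
\omega_i=|t|\omega^0+\ddb\psi_i,\qquad\dot\psi_i=\log\frac{\omega_i^n}{\Theta}.
\]
By Lemma \ref{C0} and (\ref{u0}), $\psi_i\geq-C$ on $X$ and $\psi_i\leq C_\Lambda$ on $X_\Lambda$. By Lemma \ref{C0} and (\ref{concave}), $\dot\psi_i\leq C_\Lambda$ on $X_\Lambda$. Thus the volume form is bounded above on $X_\Lambda$, and it suffices to bound $T:=\tr_{\omega_i}\omega^0$ there.

Fix $t_0<t_1<0$. Let $C_0$ be the constant in Proposition \ref{known}(2), and choose $D$ such that $D|t_1|\geq C_0(t_1-t_0)+1$. On $X\times[t_0,t_1]$, consider
\[
\mathcal E:=(t-t_0)\log T-D\psi_i .
\]
We have $\Box\psi_i=\dot\psi_i-n+|t|T$. By the arithmetic--geometric mean inequality, $-\dot\psi_i\leq n\log T+C$. Hence
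\[
\Box\mathcal E\leq(Dn+1)\log T+C-T.
\]
Since $\mathcal E\to-\infty$ along $M\setminus X$, it attains its maximum. If this happens at a time $t>t_0$, then $T\leq C$ at that point. In either case $\mathcal E\leq C$, because $\psi_i\geq-C$. So $(t-t_0)\log T\leq C_\Lambda$ on $X_\Lambda$. As $t_0$ and $t_1$ are arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)(2)]
By Lemma \ref{C2} and Proposition \ref{known}(3), a subsequence of $\omega_i(t)$ converges locally smoothly on $X\times(-\infty,0)$ to a K\"ahler--Ricci flow $\omega_\infty(t)$. By elliptic regularity, we may assume that $\psi_i$ converges as well. We may also assume that $\kappa_i$ converges. Then $U_i\to U_\infty$ locally uniformly, with all spatial derivatives.
\\

\noindent\textbf{Claim 1.} The limit flow is generated by a shrinking soliton.
\\

By (a), $\Phi_i(\cdot,\sigma)\to U_\infty(\cdot,\sigma)^*$ on the interior of $P$. By (\ref{stationary}), this limit is independent of $\sigma$. Since $\nabla U_\infty$ takes values in $P$, the function $U_\infty$ is itself independent of $\sigma$. By dominated convergence, $Z(U_i)\to Z(U_\infty)$. Passing to the limit in (\ref{nflow}), we obtain
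\begin{equation}\label{soliton}
\MA_1(U_\infty)=C\exp\big(\xi\,\partial_3U_\infty-U_\infty\big).
\end{equation}
Now $\omega_\infty(-1)=\ddb(U_\infty+7\alpha+7\beta)$. The function $y=\partial_3U_\infty$ is smooth on $X$ and satisfies $\nabla^{1,0}y=Y$. By (\ref{MA}) and (\ref{soliton}),
\[
\Ric(\omega_\infty(-1))+\ddb f=\omega_\infty(-1),\qquad f:=\xi y .
\]
Up to a function of time, the potential of $\omega_\infty(t)$ is $|t|\,U_\infty(r_1,r_2,r_3-\xi\log|t|)$. So $\omega_\infty(t)$ is the associated self-similar flow.
\\

\noindent\textbf{Claim 2.} The metric $\omega_\infty(-1)$ is complete.
\\

The estimates of Lemma \ref{C0} pass to the limit. For $r_3>0$ and any $k\geq1$, convexity gives
\[
y\geq\frac{U_\infty(r_1,r_2,r_3)-U_\infty(r_1,r_2,0)}{r_3}\geq k-\frac{C_k}{r_3}.
\]
Hence $y$ is proper on $X$. By Lemma \ref{basic}, $|\partial y|^2\leq C(y+2)$. So $\sqrt{y+2}$ is a proper Lipschitz function, and the claim follows.

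Finally, the maps $\Psi_i|_X$ are embeddings into $M$ which fix $o$. They realize the asserted pointed convergence.
\end{proof}

\section{The curvature of the limit at infinity}

Throughout this section we write $U:=U_\infty$ and $\phi:=U^*$, and we work with the metric $\omega_\infty(-1)$. By Lemma \ref{C0}, $\nabla U$ is a diffeomorphism from $\RR^3$ onto the interior of $P$, and $\phi$ is bounded on each $P_k$. We use $(x,z,y)$ as coordinates on the space of orbits, so that $r_1=\phi_x$.

We first express one component of the curvature in terms of $\phi$.

\begin{Lemma}\label{curv}
At a point with $x>0$, there are two tangent directions whose holomorphic sectional curvatures differ by
\[
\frac1x\,\frac{\partial}{\partial x}\big(x\coth\phi_x\big).
\]
\end{Lemma}

\begin{proof}
We use the coordinates (\ref{coords}) at a point of the slice, with the potential $\varphi=U+7\alpha+7\beta$. Let $\mathbf e_0\in\CC^3$ be a unit vector, put $\mathbf e=\lambda\mathbf e_0$, and let $q_0=q(\mathbf e_0)$. Regard $U$ as a function $\hat U(S,r_2,r_3)$ of $S=\cosh r_1$, and set
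\[
G:=S\hat U_S=x\coth r_1.
\]
Up to terms of bidegree $(4,0)$, $(0,4)$, and higher order,
\[
|1-\lambda^2q_0|=1-\operatorname{Re}(\lambda^2q_0)+\tfrac14|\lambda|^4|q_0|^2.
\]
So (\ref{normv}) gives, at $\lambda=0$,
\[
\varphi_{\lambda\bar\lambda}=\frac x{\sinh r_1},\qquad\varphi_{\lambda\lambda}=-q_0G,\qquad\varphi_{\lambda\bar\lambda\lambda\bar\lambda}=2\hat U_{SS}+|q_0|^2\,G_1\coth r_1,
\]
where $G_j=\partial G/\partial r_j$. The potential is even in each of $\mathbf e$, $A'$, and $B'$. Hence the only nonzero derivatives $\varphi_{\lambda\lambda\bar\bullet}$ are $\varphi_{\lambda\lambda\bar\varrho_j}=-q_0G_j$. With $(U^{jk})=(D^2U)^{-1}$, the formula for the curvature of a K\"ahler potential gives
\[
R_{\lambda\bar\lambda\lambda\bar\lambda}=-2\hat U_{SS}-|q_0|^2\big(G_1\coth r_1-U^{jk}G_jG_k\big).
\]
We have $G_k=U_{1k}\coth r_1-\delta_{1k}\,x/\sinh^2r_1$. Therefore the expression in parentheses equals
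\[
\frac x{\sinh^2r_1}\,U^{1j}G_j=\frac x{\sinh^2r_1}\,\partial_xG.
\]
Divide by $\varphi_{\lambda\bar\lambda}^2$, and compare a null vector ($q_0=0$) with a real vector ($q_0=1$).
\end{proof}

\emph{From now until the end of Proposition \ref{growth}, we assume that the scalar curvature of $\omega_\infty(-1)$ is bounded.}

For large $s$, let $\phi^s:=\phi(\cdot,\cdot,s)$, a bounded convex function on $\Sigma$, and let $V^s$ be its Legendre transform. For each $r'=(r_1,r_2)$ there is a unique $r_3$ with $U_3(r',r_3)=s$. In terms of this $r_3$,
\begin{equation}\label{partial}
V^s(r')=U(r',r_3)-sr_3,\qquad\det D^2V^s=\frac{\det D^2U}{U_{33}},\qquad\partial_s\phi^s=-\partial_sV^s=r_3.
\end{equation}
Let $\theta_s:=\theta(V^s)$, a probability measure on $\Sigma^+$, and let $\sigma:=\log s$. The following lemma says that the slices almost solve the analogue of (\ref{nflow}) for the fiber $F$.

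\begin{Lemma}\label{slices}
Uniformly on the interior of $\Sigma^+$, we have
\begin{enumerate}[(1)]
\item $\partial_\sigma\phi^s=\log(\theta_s/\nu)+c(s)+O(e^{-\sigma})$, where $c(s)$ depends only on $s$;
\item $C^{-1}\leq\theta_s/\nu\leq C$.
\end{enumerate}
Moreover, $\int x\,d\theta_s>3$.
\end{Lemma}

\begin{proof}
Differentiating the logarithm of (\ref{soliton}) in $r_3$ gives $\Delta y=\xi U_{33}-y$. Since $R=n-\xi\Delta y$ is bounded,
\begin{equation}\label{U33}
U_{33}=\frac y\xi+O(1).
\end{equation}
By (\ref{soliton}) and (\ref{partial}), the ratio $\theta_s/\nu$ is a multiple, depending only on $s$, of
\[
U_{33}\,\big((7+s)^2-z^2\big)^6\,e^{sr_3}.
\]
Since $sr_3=\partial_\sigma\phi^s$, this proves (1).

Next, (\ref{U33}) is an ordinary differential inequality for $y$ along each line in the $r_3$-direction. It gives $y=\lambda(r')e^{r_3/\xi}+O(1)$, with a uniform error. Hence $e^{-r_3/\xi}U\to\xi\lambda(r')$ as $r_3\to\infty$. Since $U$ is uniformly Lipschitz in $r'$, the function $\lambda$ is constant. It is positive because $y$ is not bounded above. So on $\{y=s\}$ we have
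\[
r_3=\xi\log(s/\lambda)+O(1/s).
\]
Thus $sr_3$ has bounded oscillation on the slice. By (1), so does $\log(\theta_s/\nu)$. Both measures have mass one, so (2) follows.

Finally, $J$ vanishes at $r_1=0$ and $e^{-V^s}J$ decays exponentially. Hence $\int_{r_1>0}\partial_1(e^{-V^s}J)\,dr'=0$. This says that $\int x\,d\theta_s=3\int\coth r_1\,d\theta_s>3$.
\end{proof}

\begin{Proposition}\label{drift}
Let $a(s):=\phi^s_x(p_*)$. Then
\[
\int\tilde\phi^s\,d\nu_*\leq C,\qquad a(s)=\eta\sigma+O(\sqrt\sigma).
\]
\end{Proposition}

\begin{proof}
Let $L_*(\sigma):=\DD(V^s,\nu_*)$. Since $r_3$ is bounded on each slice, we may differentiate under the integral signs. Recall that $\log(\nu_*/\nu)=\eta x+\mathrm{const}$, and that $\nu_*$ has barycenter $p_*$. By Lemma \ref{slices},
\begin{align*}
L_*'&=\int\log\frac{\theta_s}\nu\,d(\nu_*-\theta_s)+O(e^{-\sigma})\\
&=-H(\nu_*|\theta_s)-H(\theta_s|\nu_*)+\eta\Big(3-\int x\,d\theta_s\Big)+O(e^{-\sigma})\\
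&\leq-H(\nu_*|\theta_s)+Ce^{-\sigma}.
\end{align*}
By Lemma \ref{coercive}, $L_*\geq\frac12\int\tilde\phi^s\,d\nu_*-C$. This proves the first assertion, and it shows that
\begin{equation}\label{integrable}
\int^\infty H(\nu_*|\theta_s)\,d\sigma<\infty.
\end{equation}

We now compute $\int\phi^s\,d(\nu_*-\nu)$ in two ways. Since $\nu\leq C\nu_*$, the first assertion and (\ref{barF}) show that it equals $\frac1{27}a(s)+O(1)$. On the other hand, by Lemma \ref{slices}(1) and (\ref{barF}),
\[
\frac d{d\sigma}\int\phi^s\,d(\nu_*-\nu)=\frac\eta{27}+\int\log\frac{\theta_s}{\nu_*}\,d(\nu_*-\nu)+O(e^{-\sigma}).
\]
By (\ref{pinsker}), the integral on the right is $O(H+\sqrt H)$, where $H=H(\nu_*|\theta_s)$. By (\ref{integrable}) and the Cauchy--Schwarz inequality, its integral up to time $\sigma$ is $O(\sqrt\sigma)$. The second assertion follows.
\end{proof}

\begin{Proposition}\label{growth}
For every $\gamma'<\frac34\eta$ and all large $s$, we have $\max_{\{y=s\}}|{\Rm}|\geq s^{\gamma'}$.
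\end{Proposition}

\begin{proof}
Fix a small $\varepsilon>0$. Write $r_*=\nabla\phi^s(p_*)=(a,b)$, and put
\[
\tilde V:=V^s-3r_1+\phi^s(p_*).
\]
By Proposition \ref{drift} and convexity, $\tilde\phi^s\leq C_\varepsilon$ at the two interior points $(\varepsilon,\pm1)$ of $\Sigma^+$. Also $\tilde\phi^s\geq0$ everywhere. So (\ref{shift}) gives
\[
(3-\varepsilon)(a-r_1)+|r_2-b|-C_\varepsilon\leq\tilde V\leq C|r'-r_*|.
\]
In the variable $r'$, the measure $\theta_s$ is proportional to $e^{-\tilde V}Je^{-3r_1}dr'$. The factor $Je^{-3r_1}$ is at most $1$, and it is bounded below for $r_1\geq1$. By the upper bound on $\tilde V$, the total mass of $e^{-\tilde V}Je^{-3r_1}dr'$ is at least some $c>0$. The lower bound on $\tilde V$ and Lemma \ref{slices}(2) then give
\[
\nu\big(\{\phi^s_x\leq1\}\big)\leq C\,\theta_s\big(\{\phi_x^s\leq1\}\big)\leq C_\varepsilon e^{-(3-\varepsilon)a}.
\]

The rectangle $(0,\delta]\times[-1,1]$ has $\nu$-measure $c\delta^4$. Take
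\[
\delta:=C_\varepsilon'e^{-(3-\varepsilon)a/4},
\]
with $C_\varepsilon'$ sufficiently large. Then the rectangle contains a point $(x_0,z_0)$ at which $\phi_x^s>1$. By convexity, $\phi^s_x(x,z_0)>1$ for all $x\in[\delta,2\delta]$. On this segment the function $G=x\coth\phi_x$ satisfies $x\leq G\leq x\coth1$. Hence
\[
G(2\delta)-G(\delta)\geq(2-\coth1)\delta\geq\frac\delta2.
\]
So $x^{-1}\partial_xG\geq\frac1{4\delta}$ at some point of the segment. By Lemma \ref{curv}, $|{\Rm}|\geq c/\delta$ there. Since $a=(\eta+o(1))\log s$ by Proposition \ref{drift}, and $\varepsilon$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
If the scalar curvature of $\omega_\infty(-1)$ is unbounded, then so is its curvature. Otherwise Proposition \ref{growth} applies. The other time slices are isometric to rescalings of this one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
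The scalar curvature is bounded by Proposition \ref{known}(5), so Proposition \ref{growth} applies. By Proposition \ref{known}(4), the ball $B(o,\rho)$ contains the level set $\{y=c\rho^2\}$ for some $c>0$ and all large $\rho$. It remains to choose $\gamma'$ with $\gamma<2\gamma'<\frac32\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{alldim}]
Take the product of the flow on $M$ with a static flat torus of dimension $k\geq0$. Its rescalings subconverge to $X\times\RR^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
If $k(\rho,t_i)\to\infty$ for some fixed $\rho$ and some $t_i\nearrow0$, then Theorem \ref{main}(1) fails for $\tau_i=|t_i|$. This proves the first assertion. Suppose that the second is false. Since $k$ is nondecreasing in $\rho$, there are then $\rho_i\to\infty$ and $t_i\nearrow0$ with $k(\rho_i,t_i)\leq C$. A limit along $\tau_i=|t_i|$ would have bounded curvature at time $-1$, contradicting Theorem \ref{main}(3).
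\end{proof}

\begin{thebibliography}{LOQW26}

\bibitem[Bam20]{Bam20} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[BCCD24]{BCCD24} R. Bamler, C. Cifarelli, R. Conlon, and A. Deruelle, \emph{A new complete two-dimensional shrinking gradient K\"ahler--Ricci soliton}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem[BB13]{BB13} R. Berman and B. Berndtsson, \emph{Real Monge--Amp\`ere equations and K\"ahler--Ricci solitons on toric log Fano varieties}, Ann. Fac. Sci. Toulouse Math. \textbf{22} (2013).

\bibitem[CZ10]{CZ10} H.-D. Cao and D. Zhou, \emph{On complete gradient shrinking Ricci solitons}, J. Differential Geom. \textbf{85} (2010).

\bibitem[CMZ21]{CMZ21} P.-Y. Chan, Z. Ma, and Y. Zhang, \emph{Ancient Ricci flows with asymptotic solitons}, arXiv preprint (2021).

\bibitem[CFSZ20]{CFSZ20} B. Chow, M. Freedman, H. Shin, and Y. Zhang, \emph{Curvature growth of some 4-dimensional gradient Ricci soliton singularity models}, Adv. Math. \textbf{372} (2020); arXiv:1903.09181.

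\bibitem[CCHZ26]{CCHZ26} C. Cifarelli, R. Conlon, M. Hallgren, and J. Zhang, \emph{Finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, arXiv:2609.16733.

\bibitem[CHM25]{CHM25} R. Conlon, M. Hallgren, and Z. Ma, \emph{Non-collapsed finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, arXiv:2502.19804.

\bibitem[Del19]{Del19} T. Delcroix, \emph{Examples of K-unstable Fano manifolds}, arXiv:1911.08300.

\bibitem[Del20]{Del20} T. Delcroix, \emph{K-stability of Fano spherical varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

\bibitem[GS16]{GS16} B. Guo and J. Song, \emph{On Feldman--Ilmanen--Knopf's conjecture for the blow-up behavior of the K\"ahler Ricci flow}, Math. Res. Lett. \textbf{23} (2016).

\bibitem[Ham95]{Ham95} R. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II, International Press, 1995.

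\bibitem[JS26]{JS26} W. Jian and J. Song, \emph{Type I estimates for the K\"ahler--Ricci flow I}, arXiv:2609.39620.

\bibitem[JST23]{JST23} W. Jian, J. Song, and G. Tian, \emph{Finite time singularities of the K\"ahler--Ricci flow}, arXiv:2310.07945.

\bibitem[LOQW26]{LOQW26} F. Li, J. Ou, Y. Qu, and G. Wu, \emph{Curvature estimates for gradient shrinking Ricci solitons}, arXiv:2611.11799.

\bibitem[LTZ24]{LTZ24} Yan Li, G. Tian, and X. Zhu, \emph{Singular limits of K\"ahler--Ricci flow on Fano $G$-manifolds}, Amer. J. Math. \textbf{146} (2024).

\bibitem[LZ26]{LZ26} Yu Li and J. Zhang, \emph{Scalar curvature bounds and tangent cones for K\"ahler--Ricci shrinkers}, arXiv:2610.05643.

\bibitem[MW11]{MW11} O. Munteanu and M.-T. Wang, \emph{The curvature of gradient Ricci solitons}, Math. Res. Lett. \textbf{18} (2011).

\bibitem[MW15]{MW15} O. Munteanu and J. Wang, \emph{Geometry of shrinking Ricci solitons}, Compos. Math. \textbf{151} (2015).

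\bibitem[Per02]{Per02} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[SW12]{SW12} M. Sherman and B. Weinkove, \emph{Interior derivative estimates for the K\"ahler--Ricci flow}, Pacific J. Math. \textbf{257} (2012).

\bibitem[ST07]{ST07} J. Song and G. Tian, \emph{The K\"ahler--Ricci flow on surfaces of positive Kodaira dimension}, Invent. Math. \textbf{170} (2007).

\bibitem[Sto22]{Sto22} M. Stolarski, \emph{Closed Ricci flows with singularities modeled on asymptotically conical shrinkers}, arXiv:2202.03386.

\bibitem[SZ24]{SZ24} S. Sun and J. Zhang, \emph{K\"ahler--Ricci shrinkers and Fano fibrations}, arXiv:2410.09661.

\bibitem[TZ06]{TZ06} G. Tian and Z. Zhang, \emph{On the K\"ahler--Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B \textbf{27} (2006).

\bibitem[WZ04]{WZ04} X.-J. Wang and X. Zhu, \emph{K\"ahler--Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math. \textbf{188} (2004).

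\bibitem[XZ26]{XZ26} T. Xu and Z. Zhang, \emph{Collapsed finite time singularities of the K\"ahler--Ricci flow on complex surfaces are of Type I}, arXiv:2609.18834.

\end{thebibliography}

\end{document}
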